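\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem,geometry}
\setenumerate{label={\rm(\alph*)}}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\LP}{\mathcal{P}}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\hold}{\operatorname{C}}
\newcommand{\bv}{\operatorname{BV}}
\newcommand{\lin}{\operatorname{Lin}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}

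\begin{document}
\title[Endpoint Sobolev inequalities without ellipticity]{Endpoint Sobolev inequalities without ellipticity\\ and canceling operators of real principal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limiting Sobolev inequality
\[
\|D^{k-j}u\|_{\lebe^{n/(n-j)}}\leq C\|\A u\|_{\lebe^1},\qquad u\in\hold^\infty_c(\R^n),
\]
for homogeneous operators $\A$ of order $k$ that are \emph{not} elliptic. In the elliptic case, it is characterized by \textsc{Van Schaftingen}'s cancellation if $j<n$ and by \textsc{Rai\c{t}\u{a}}'s weak cancellation if $j=n$. We prove that both characterizations hold unchanged for systems of real principal type, under a curvature condition on the characteristic set that depends on $j$. For $j=n$, it suffices that this set contains no hyperplane.

If the characteristic set consists of light cones, the admissible range of $j$ begins near $n/4+1$. We find it exactly for $n\leq7$, and up to at most one value of $j$ in every other dimension. In particular, a real scalar operator of second order satisfies the inequality with $j=2$ if and only if it is the wave operator in one, two, or three space dimensions. Dually, these are the only dimensions in which $\Box v=g$ has a bounded solution for every $g\in\lebe^{n/2}(\R^n)$.
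\end{abstract}
\maketitle

\section{Introduction}
\subsection{Second order operators}
Let $n\geq2$ and let $V,W$ be finite dimensional real inner product spaces. We consider operators and their symbols
\begin{align}\label{eq:A}
\A u=\sum_{|\alpha|=k}A_\alpha\partial^\alpha u,\qquad \A[\xi]=\sum_{|\alpha|=k}\xi^\alpha A_\alpha,\qquad A_\alpha\in\lin(V,W).
\end{align}
For $1\leq j\leq\min\{k,n\}$, and with $n/0=\infty$, we ask when
\begin{align}\tag{$\mathrm S_j$}\label{eq:S}
\|D^{k-j}u\|_{\lebe^{n/(n-j)}}\lesssim\|\A u\|_{\lebe^1}\qquad\text{for all }u\in\hold^\infty_c(\R^n,V).
\end{align}
The answer is known if $\A$ is \emph{elliptic}, i.e., if $\A[\xi]$ is injective for all $\xi\neq0$. Following the work of \textsc{Bourgain} and \textsc{Brezis} \cite{BB}, \textsc{Van Schaftingen} \cite{VS} proved that for $j<n$ the inequality holds if and only if $\A$ is \emph{canceling}:
\[
I_\A\coloneqq\bigcap_{\xi\in\mathbb S^{n-1}}\im\A[\xi]=\{0\}.
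\]
For $j=n$, cancellation is sufficient by \cite{BVS}. The exact condition, found by \textsc{Rai\c{t}\u{a}} \cite[Thm.~1.3]{R}, is \emph{weak cancellation}:
\begin{align}\tag{WC}\label{eq:WC}
\mathcal Lw\coloneqq\int_{\mathbb S^{n-1}}\A^\dagger[\xi]w\otimes^{k-n}\xi\dif\mathscr H^{n-1}(\xi)=0\qquad\text{for all }w\in I_\A.
\end{align}
Here $\A^\dagger[\xi]=(\A^*[\xi]\A[\xi])^{-1}\A^*[\xi]$.

Ellipticity is necessary for \eqref{eq:S} when $j=1$ \cite[Thm.~1.3]{VS}, but not when $j\geq2$. It is pointed out in \cite[Sec.~1.2]{R} that no general method is available beyond the elliptic class, even for weak--type bounds. The examples quoted there, $\partial_1\cdots\partial_n$ \cite{PVS} and $(\partial_1\partial_2,\partial_3\partial_4)$ on $\R^4$ \cite[Prop.~5.4]{VS}, have flat characteristic sets and are treated by integration along lines. In this paper we develop a theory for curved characteristic sets. Its simplest consequence is the following classification.

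\begin{theorem}\label{thm:second}
Let $\A=\sum a_{il}\partial_i\partial_l$ be a scalar operator with real coefficients on $\R^n$. Then
\begin{align}\label{eq:second}
\|u\|_{\lebe^{n/(n-2)}}\lesssim\|\A u\|_{\lebe^1}\qquad\text{for all }u\in\hold^\infty_c(\R^n)
\end{align}
if and only if $n\leq4$ and, after a linear change of variables, $\pm\A$ is the wave operator $\Box=\partial_t^2-\Delta_y$, $(t,y)\in\R\times\R^{n-1}$.
\end{theorem}

By the Hahn--Banach and Banach--Steinhaus Theorems, it follows that \emph{$\Box v=g$ has a bounded solution for every $g\in\lebe^{n/2}(\R^n)$ if and only if $n\leq4$}. For the Laplacian, this is false in every dimension $n\geq2$.

Inequality \eqref{eq:second} is not a bound for a solution operator: the retarded fundamental solution of $\Box$ is not in $\lebe^2_{\mathrm{loc}}$ if $n=3$, and is a singular measure if $n=4$. It holds because a test function has to absorb all the waves that it emits. The case $n=4$ shows this in one line. If $H$ is the indicator function of $\{t>|y|\}$, then $\Box^2H=8\pi\delta_0$ \cite{Riesz}, so
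\begin{align}\label{eq:oneline}
8\pi\|u\|_{\lebe^2}^2=\langle H\star\Box u,\Box u\rangle\leq\|\Box u\|_{\lebe^1}^2.
\end{align}

\subsection{Operators of real principal type}
We write
\[
\Sigma\coloneqq\{\xi\in\R^n\setminus\{0\}\colon\A[\xi]\text{ is not injective}\}
\]
for the \emph{characteristic set}, and work with the following class (cp.\ \cite{Dencker} for square systems).

\begin{definition}
An operator $\A$ as in \eqref{eq:A} is of \emph{real principal type} if $\Sigma$ is a smooth hypersurface, possibly empty, $\dim\ker\A[\xi]$ is locally constant on $\Sigma$, and $|\A[\xi]v|\gtrsim\dist(\xi,\Sigma)|v|$ for $v\in V$ and $\xi$ near any given point of $\Sigma$.
\end{definition}

This includes elliptic operators, real scalar operators with simple characteristics, and the system of isotropic elastic waves. We do not modify the definition of $I_\A$, so the intersection also runs over the characteristic directions. For instance, every non--elliptic scalar operator is canceling. We will see that $\A^\dagger[\cdot]w$ extends smoothly across $\Sigma$ if $w\in I_\A$, so \eqref{eq:WC} remains meaningful.

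We say that $\Sigma$ has \emph{Fourier decay $\gamma$} if, for each $a\in\hold^\infty_c(\Sigma)$,
\[
\left|\int_\Sigma\e^{\imag x\cdot\xi}a(\xi)\dif\mathscr H^{n-1}(\xi)\right|\leq C_a(1+|x|)^{-\gamma}.
\]
If $d$ principal curvatures are non--zero at each point, this holds with $\gamma=d/2$ \cite{Littman}. Since $\Sigma$ is a cone, $d\leq n-2$. Our main result is:

\begin{theorem}\label{thm:main}
Let $\A$ be of real principal type and $1\leq j\leq\min\{k,n\}$. Assume one of the following:
\begin{enumerate}
\item\label{it:a} $j\geq n/2$, and $\Sigma$ has Fourier decay $\gamma>(n-j)/j$;
\item\label{it:b} $j<n/2$, and $\Sigma$ has more than $2(n+1-2j)$ non--zero principal curvatures at each point.
\end{enumerate}
If $j<n$, then \eqref{eq:S} holds if and only if $\A$ is canceling. If $j=n$, then \eqref{eq:S} holds if and only if $\A$ satisfies \eqref{eq:WC}.
\end{theorem}

If $\Sigma$ is empty, the assumptions are void and we recover the two elliptic theorems, which our proof of Theorem~\ref{thm:main} does not use. If $j=n$, assumption~\ref{it:a} holds as soon as $\Sigma\cup\{0\}$ contains no hyperplane (Remark~\ref{rk:hyperplane}). Example~\ref{ex:knapp} shows that the bound on $\gamma$ in \ref{it:a} cannot be lowered in general.

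\subsection{Light cones}
By a \emph{light cone} we mean the set of non--zero null vectors of a quadratic form of signature $(1,n-1)$. For light cones, Theorem~\ref{thm:main} applies when $j>\max\{2,n/4+1\}$. Lorentz invariance forces the restriction $j\geq2$. The threshold $n/4+1$ has a different origin, namely waves that are emitted by one thin set and refocus on another. The next result treats the borderline $j=2$ and shows that this threshold is essentially optimal.

\begin{theorem}\label{thm:cones}
Let $n\geq3$ and let $\A$ be of real principal type, with $\Sigma$ a non--empty disjoint union of finitely many light cones. Let $1\leq j\leq\min\{k,n\}$.
\begin{enumerate}
\item\label{it:pos} If $4j\geq n+5$ or $(n,j)=(4,2)$, then \eqref{eq:S} holds if and only if $\A$ is canceling (for $j<n$), respectively satisfies \eqref{eq:WC} (for $j=n$).
\item\label{it:neg} If $4j\leq n+2$ or $(n,j)=(5,2)$, then \eqref{eq:S} fails.
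\end{enumerate}
\end{theorem}

This is a complete characterization if $n\leq7$ or $n\equiv2,3\pmod4$. We do not decide the remaining cases, in which $n\geq8$ and $4j\in\{n+3,n+4\}$. Nor do we characterize \eqref{eq:S} for arbitrary singular characteristic sets.

\subsection{A general criterion}
The proof of Theorem~\ref{thm:main} for $j<n$ has two independent parts: an estimate at unit frequency, and a summation over frequencies. The second part needs no structure.

\begin{definition}
A \emph{null kernel} of $\A$ is a Lipschitz map $\Phi\colon\R^n\to\lin(W,W)$, possibly with complex entries, such that $|\Phi(x)|\lesssim(1+|x|)^{-\gamma}$ for some $\gamma>0$ and $\Phi\star\A u=0$ for all Schwartz maps $u$.
\end{definition}

Let $\LP_0$ denote the Littlewood--Paley projection to $|\xi|\sim1$.

\begin{theorem}\label{thm:general}
Let $\A$ be any operator as in \eqref{eq:A} and $1\leq j\leq\min\{k,n-1\}$. Suppose that $\A$ has a null kernel with $\Phi(0)=\id$, and that for some $p>1$
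\begin{align}\label{eq:unit}
\|\LP_0u\|_{\lebe^{n/(n-j)}}\lesssim\|\A u\|_{\lebe^p}\qquad\text{for all }u\in\Sch(\R^n,V).
\end{align}
Then \eqref{eq:S} holds.
\end{theorem}

Behind this is a Besov embedding for $\A u$, Proposition~\ref{prop:besov}. Such embeddings are known when $\A u$ is annihilated by a cocanceling operator \cite{VS}, and, by a theorem of \textsc{Stolyarov} \cite{StoHLS}, in closed translation and dilation invariant subspaces of $\Sch'$ without Dirac masses. Neither result applies to $\Box$, whose range is dense in $\Sch'$. Our argument uses only one slowly decaying solution of the adjoint equation.

We next compare with other earlier work and indicate the ideas that we borrow. For $p>1$, Sobolev inequalities for non--elliptic second order operators were proved by \textsc{Kenig}, \textsc{Ruiz}, and \textsc{Sogge} \cite{KRS}; see also \cite{JKL}. These are uniform in the lower order terms, and for $n\geq3$ their range stays away from $p=1$. That division by a symbol improves when the Fourier transform of the datum vanishes on the characteristic surface goes back to \textsc{Agmon} \cite{Agmon}. \textsc{Goldberg} \cite{Goldberg} proved $\lebe^p\to\lebe^2$ bounds of this kind for the Helmholtz operator; see also \cite{StoSurf,GS}. Proposition~\ref{prop:large} below is a variant of these bounds. We know of no precedent for Proposition~\ref{prop:small}, which reaches exponents below $2$.

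Bounded bilinear kernels, as in \eqref{eq:oneline}, were used for $\lebe^1$--estimates in \cite{Mazya,KMS}, and for non--elliptic anisotropic operators in the plane in \cite{StoBil}. Multiplying two different representations of $u$ is the idea of \textsc{Gagliardo} \cite{Gagliardo}. Our treatment of $j=n$ follows the scheme of \cite{BVS,R}. Lemma~\ref{lem:even} is a form of the known extra cancellation of even singular integrals \cite{MOV}.

\medskip
The paper is organized as follows. In Section~\ref{sec:prel} we fix notation, construct null kernels, and reduce to a half--wave equation. Theorems~\ref{thm:general}, \ref{thm:main}, and \ref{thm:cones} are proved in Sections~\ref{sec:general}, \ref{sec:main}, and \ref{sec:cones}, respectively. Section~\ref{sec:second} contains the proof of Theorem~\ref{thm:second} and examples.

\section{Preliminaries}\label{sec:prel}
We complexify $V$ and $W$ when convenient. By density, \eqref{eq:S} is equivalent to the same inequality on the Schwartz space $\Sch$. We write $\|\cdot\|_p$ for the $\lebe^p$--norm, $p'=p/(p-1)$, $\langle t\rangle=1+|t|$, and $m(D)$ for the Fourier multiplier with symbol $m$. Irrelevant non--zero constants, such as the factor $\imag^k$ in $\widehat{\A u}=\imag^k\A[\xi]\hat u$, are omitted.

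Fix a radially non--increasing $\varphi_0\in\hold^\infty_c(B_2(0))$ that equals $1$ on $B_1(0)$. Set
\[
\varphi=\varphi_0-\varphi_0(2\,\cdot),\qquad\hat\psi=\varphi,\qquad\LP_\ell=\varphi(2^{-\ell}D),\qquad\widetilde\LP_\ell=\LP_{\ell-1}+\LP_\ell+\LP_{\ell+1}.
\]
The sums $\sum_{|\ell|\leq N}\LP_\ell$ telescope, so they are uniformly bounded on $\lebe^1$ and on $\lebe^\infty$. For $1<q<\infty$ and $v\in\Sch$, the Littlewood--Paley Theorem gives
\begin{align}\label{eq:LP}
\big\|(\|\LP_\ell v\|_q)_\ell\big\|_{\ell^{\max\{q,2\}}}\lesssim\|v\|_q\lesssim\big\|(\|\LP_\ell v\|_q)_\ell\big\|_{\ell^{\min\{q,2\}}}.
\end{align}

\subsection{The symbol near the characteristic set}
\begin{lemma}\label{lem:normal}
Let $\A$ be of real principal type, $\xi_0\in\Sigma$, and let $\rho$ be a smooth defining function of $\Sigma$ near $\xi_0$. Then, near $\xi_0$:
\begin{enumerate}
\item\label{it:left} there is a smooth $L$ such that $L(\xi)\A[\xi]=\rho(\xi)\id$;
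\item\label{it:right} there are smooth $v$ and $w$ such that $v(\xi_0)\neq0$ and $\A[\xi]v(\xi)=\rho(\xi)w(\xi)$;
\item\label{it:smooth} for $w\in I_\A$, the map $\A^\dagger[\cdot]w$ extends smoothly across $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernels of $\A[\xi]$ form a smooth bundle over $\Sigma$. So there are a splitting $V=V_0\oplus V_1$ and a smooth invertible $G(\xi)$ such that $G(\xi)V_0=\ker\A[\xi]$ on $\Sigma$. Dividing by $\rho$ on $V_0$, we obtain a smooth $E(\xi)\in\lin(V,W)$ with
\[
\A[\xi]G(\xi)=E(\xi)\big(\rho(\xi)\id_{V_0}\oplus\id_{V_1}\big).
\]
We claim that $E(\xi_0)$ is injective. Let $E(\xi_0)(a_0+a_1)=0$ with $a_i\in V_i$. For $\xi$ on the normal line through $\xi_0$ and $s=\rho(\xi)$, we have
\[
|s||a_0+sa_1|\lesssim|\A[\xi]G(\xi)(a_0+sa_1)|=|s||E(\xi)(a_0+a_1)|=O(s^2).
\]
Hence $a_0=0$. Then $G(\xi_0)a_1\in\ker\A[\xi_0]$, so $a_1=0$.

Let $E^\dagger$ be a smooth left inverse of $E$. For \ref{it:left}, take $L=G(\id_{V_0}\oplus\rho\id_{V_1})E^\dagger$. For \ref{it:right}, take $v=Ga_0$ and $w=Ea_0$ with $0\neq a_0\in V_0$. For \ref{it:smooth}, write $E^\dagger w=z_0+z_1$ with $z_i\in V_i$. Since $w\in\im\A[\xi]$ also for $\xi\in\Sigma$, the map $z_0$ vanishes on $\Sigma$. Therefore $\A^\dagger w=G(z_0/\rho+z_1)$ is smooth.
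\end{proof}

\subsection{Null kernels}
By homogeneity of $\A$, all dilates of a null kernel are null kernels. Let $\Pi$ be the orthogonal projection of $W$ onto $I_\A^\perp$.

\begin{lemma}\label{lem:null}
Let $\A$ be of real principal type and let $\Sigma$ have Fourier decay $\gamma>0$. Then $\A$ has a null kernel with $\Phi(0)=\Pi$.
\end{lemma}
\begin{proof}
Let $N(\xi)$ be the orthogonal projection onto $(\im\A[\xi])^\perp$. It is smooth along $\Sigma$, and smooth outside $\Sigma\cup\{0\}$. Choose finitely many $\xi_i\neq0$ such that $\bigcap_i\ker N(\xi_i)=I_\A$. Let $\sigma_i$ be a non--negative measure with a smooth, compactly supported density that is positive at $\xi_i$. We take it on $\Sigma$ if $\xi_i\in\Sigma$, and on $\R^n\setminus(\Sigma\cup\{0\})$ otherwise. Put
\[
\Psi(x)=\sum_i\int\e^{\imag x\cdot\xi}N(\xi)\dif\sigma_i(\xi).
\]
Then $\Psi$ is Lipschitz and $|\Psi(x)|\lesssim\langle x\rangle^{-\gamma}$. Also $\Psi\star\A u=0$, since $N(\xi)\A[\xi]=0$. The matrix $\Psi(0)$ is symmetric and non--negative, with kernel $I_\A$. Multiplying $\Psi$ on the left by the pseudo--inverse of $\Psi(0)$, we obtain $\Phi$.
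\end{proof}

\subsection{Reduction to a half--wave equation}\label{sec:half}
Let $\A$ be of real principal type. We split $\varphi$ into finitely many smooth pieces $\chi$ with small supports. If the support of $\chi$ misses $\Sigma$, then $\chi(D)u=(\chi\A^\dagger)(D)\A u$ is the convolution of $\A u$ with a Schwartz function.

The other pieces are supported close to a point $\xi_0=(\tau_0,\eta_0)\in\Sigma$. After a rotation, we write $x=(t,y)$ and $\xi=(\tau,\eta)$ in $\R\times\R^{n-1}$, so that $\Sigma=\{\tau=h(\eta)\}$ near $\xi_0$. With $L$ as in Lemma~\ref{lem:normal} for $\rho=\tau-h(\eta)$, let
\begin{align}\label{eq:UF}
U=\chi(D)u,\qquad F=(\chi L)(D)\A u.
\end{align}
These are Schwartz maps, $\hat F=(\tau-h(\eta))\hat U$, and $\|F\|_p\lesssim\|\A u\|_p$ for all $p$.

Let $a\in\hold^\infty_c(\R^{n-1})$ be real, supported in a small ball around $\eta_0$, and equal to $1$ on the projection of the support of $\chi$. Put $S(t)=(\e^{\imag th}a)(D_y)$. If $\Sigma$ has Fourier decay $\gamma$, the convolution kernel of $S(t)$ satisfies
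\begin{align}\label{eq:disp}
|S(t,y)|\lesssim(1+|t|+|y|)^{-\gamma}.
\end{align}
Since $U$ decays both as $t\to-\infty$ and as $t\to\infty$, there are two Duhamel formulas:
\begin{align}\label{eq:duhamel}
U(t)=\imag\int_{-\infty}^tS(t-s)F(s)\dif s=-\imag\int_t^\infty S(t-s')F(s')\dif s'.
\end{align}
Pairing them, we obtain for each bounded function $\phi$ on $\R^{n-1}$ that
\begin{align}\label{eq:energy}
\int\phi\,|U(t)|^2\dif y=-\iint_{s<t<s'}\big\langle S(s'-t)\,\phi\,S(t-s)F(s),F(s')\big\rangle\dif s\dif s'.
\end{align}
The point of \eqref{eq:energy} is that $s$ and $s'$ lie on opposite sides of $t$. Therefore the energy at time $t$ is controlled by the dispersive estimate for the time $s'-s$.

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}
\begin{proposition}\label{prop:besov}
Suppose that $\A$ has a null kernel with $\Phi(0)=\id$, and let $1<p<\infty$. Then, for $u\in\Sch$ and $f=\A u$,
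\begin{align}\label{eq:besov}
\sum_{\ell\in\mathbb Z}2^{-\ell n(p-1)}\|\LP_\ell f\|_p^p\lesssim\|f\|_1^p.
\end{align}
Consequently, if $q<\infty$, $p\leq\min\{q,2\}$, and $v\in\Sch$ satisfies
\begin{align}\label{eq:pieces}
\|\LP_\ell v\|_q\lesssim2^{-\ell n/p'}\|\widetilde\LP_\ell f\|_p\qquad\text{for all }\ell\in\mathbb Z,
\end{align}
then $\|v\|_q\lesssim\|f\|_1$.
\end{proposition}
\begin{proof}
The second claim follows from the first and \eqref{eq:LP}. To prove the first, we may assume that $\mu=|f|\mathscr L^n$ is a probability measure. Let
\[
b_\ell(x)=\left|\int\psi(2^\ell(x-y))f(y)\dif y\right|=2^{-\ell n}|\LP_\ell f(x)|\leq\|\psi\|_\infty.
\]
Fix $\varepsilon>0$ with $n\varepsilon<p-1$. By the layer cake formula, it suffices to show that for all small $\delta>0$
\begin{align}\label{eq:count}
\sum_\ell2^{\ell n}\mathscr L^n(\{b_\ell>\delta\})\lesssim\delta^{-1-n\varepsilon}\log^2(1/\delta).
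\end{align}
Let $K=\delta^{-\varepsilon}$ and $N=\lceil C_0\log(1/\delta)\rceil$, where $C_0$ is a large constant. Put
\[
m_\ell(z)=\mu(B(z,2^{-\ell})),\qquad g_\ell(z)=\log\frac{m_{\ell-N}(z)+\delta}{m_{\ell+N}(z)+\delta}\geq0.
\]
By telescoping,
\begin{align}\label{eq:tele}
\sum_\ell g_\ell(z)\leq2N\log(1+1/\delta)\qquad\text{for every }z.
\end{align}

Suppose that $b_\ell(x)>\delta$, and write $r=2^{-\ell}$. The rapid decay of $\psi$ gives $\mu(B(x,Kr))\gtrsim\delta$. Next, let $z\in B(x,2Kr)$. As $\Phi$ is a null kernel,
\[
b_\ell(x)=\left|\int\Big[\psi\Big(\frac{x-y}r\Big)\id-\psi\Big(\frac{x-z}r\Big)\Phi\Big(\frac{z-y}r\Big)\Big]f(y)\dif y\right|.
\]
The bracket is bounded. It is $O(2^{-N})$ if $|y-z|<2^{-N}r$, because it is Lipschitz at scale $r$ and vanishes at $y=z$. It is $O(2^{-\gamma N})$ if $|y-z|\geq2^Nr$. For large $C_0$, both bounds are below $\delta/2$, so
\begin{align}\label{eq:annulus}
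m_{\ell-N}(z)-m_{\ell+N}(z)\gtrsim\delta\qquad\text{for all }z\in B(x,2Kr).
\end{align}
Consider the balls $B_i=B(x,Kr+i2^{-N}r)$, $i\geq0$. Their measures lie between $c\delta$ and $1$, so there is $i\lesssim\log(1/\delta)$ with $\mu(B_{i+1})\leq2\mu(B_i)$. Then $B_i\subset B(x,2Kr)$. For $z\in B_i$ we have $m_{\ell+N}(z)+\delta\lesssim\mu(B_i)$, so \eqref{eq:annulus} gives $g_\ell(z)\gtrsim\delta/\mu(B_i)$. Hence
\[
\int_{B(x,2Kr)}g_\ell\dif\mu\gtrsim\delta\qquad\text{whenever }b_\ell(x)>\delta.
\]
Integrating in $x$, we get $\delta\,\mathscr L^n(\{b_\ell>\delta\})\lesssim K^n2^{-\ell n}\int g_\ell\dif\mu$. Together with \eqref{eq:tele}, this proves \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $q=n/(n-j)$. Applying \eqref{eq:unit} to $\widetilde\LP_0u$, we get $\|\LP_0u\|_q\lesssim\|\widetilde\LP_0\A u\|_p$. By Bernstein's inequality we may decrease $p$, so that $1<p\leq\min\{q,2\}$. Rescaling gives \eqref{eq:pieces} for $v=D^{k-j}u$, and Proposition~\ref{prop:besov} applies.
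\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
\subsection{Necessity}
No curvature is needed for this part. Let $0\neq w\in I_\A$. By Lemma~\ref{lem:normal}\ref{it:smooth}, $v=\A^\dagger[\cdot]w$ is smooth and $(-k)$--homogeneous on $\R^n\setminus\{0\}$, and $\A[\xi]v(\xi)=w$. Define $u_N\in\Sch$ by
\[
\hat u_N=\sum_{|\ell|\leq N}\varphi(2^{-\ell}\,\cdot)\,v.
\]
Then $\|\A u_N\|_1\lesssim1$. If $j<n$, the norm $\|\LP_\ell D^{k-j}u_N\|_{n/(n-j)}$ equals the same positive constant for all $|\ell|<N$, by scaling. So \eqref{eq:S} fails, by \eqref{eq:LP}. If $j=n$, polar coordinates give $D^{k-n}u_N(0)=c(2N+1)\mathcal Lw$ with $c\neq0$. So \eqref{eq:S} forces $\mathcal Lw=0$.

\subsection{Sufficiency for $j=n$}
By \eqref{eq:UF} and the first formula in \eqref{eq:duhamel}, we have $\LP_0D^{k-n}u=K\star\A u$. Here $K$ is a finite sum of Schwartz functions and of convolutions of Schwartz functions with kernels $\mathbf 1_{\{t>0\}}S(t,y)$. Thus $\hat K$ is supported in the support of $\varphi$ and, by \eqref{eq:disp}, $K$ is Lipschitz with $|K(x)|\lesssim\langle x\rangle^{-\gamma}$.

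Let $w\in I_\A$, and let $u_2$ be as in the previous subsection. Then $Kw=K\star\A u_2=\LP_0D^{k-n}u_2$, so $K(0)w=c\mathcal Lw$. Therefore \eqref{eq:WC} means that $K(0)=K(0)\Pi$. With $\Phi$ from Lemma~\ref{lem:null}, the kernel $K'=K-K(0)\Phi$ vanishes at the origin, so
\[
|K'(x)|\lesssim\min\{|x|,|x|^{-\gamma}\},\qquad\text{whence}\qquad\sup_x\sum_{\ell\in\mathbb Z}|K'(2^\ell x)|<\infty.
\]
Since $\Phi$ is a null kernel, scaling gives
\[
D^{k-n}u(x)=\sum_{\ell\in\mathbb Z}\int K'(2^\ell(x-x'))\A u(x')\dif x',
\]
and $(\mathrm S_n)$ follows.

\subsection{Sufficiency for $n/2\leq j<n$}
If $\A$ is canceling, Lemma~\ref{lem:null} provides a null kernel with $\Phi(0)=\id$. By Theorem~\ref{thm:general} and Section~\ref{sec:half}, it remains to show that $\|U\|_q\lesssim\|F\|_p$ for $q=n/(n-j)$ and some $p>1$. Since $1/(q-1)=(n-j)/j$, the following statement covers case \ref{it:a}.

\begin{proposition}\label{prop:large}
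Let $2\leq q<\infty$ and assume \eqref{eq:disp} with $\gamma>1/(q-1)$. Then $\|U\|_q\lesssim\|F\|_p$ for all $p>1$ close to $1$.
\end{proposition}
\begin{proof}
Let $\beta=\gamma(2/p-1)$. By interpolation, $S(t)$ maps $\lebe^p$ to $\lebe^{p'}$ with norm $\lesssim\langle t\rangle^{-\beta}$. By Bernstein's inequality, the same bound holds into $\lebe^\infty$. Put $g(s)=\|F(s)\|_p$ and $G_\beta=\langle\cdot\rangle^{-\beta}\star g$. From \eqref{eq:duhamel} we get $\|U(t)\|_\infty\lesssim G_\beta(t)$. For $s<t<s'$ we have $\langle s'-s\rangle^2\geq\langle t-s\rangle\langle s'-t\rangle$, so \eqref{eq:energy} with $\phi=1$ gives $\|U(t)\|_2\lesssim G_{\beta/2}(t)$. By H\"older's inequality,
\[
\|U\|_q^q\lesssim\int G_{\beta/2}^2G_\beta^{q-2}\dif t\leq\|G_{\beta/2}\|_{2(q-1)}^2\|G_\beta\|_{q-1}^{q-2},
\]
where the last factor is absent if $q=2$. For $p$ close to $1$, we have $\beta>1/(q-1)+2/p'$. Young's inequality then bounds both norms by $\|g\|_p=\|F\|_p$.
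\end{proof}

\subsection{Sufficiency for $j<n/2$}\label{sec:small}
We now assume that $D^2h(\eta_0)$ has rank at least $d$, and we set $\gamma=d/2$. In case \ref{it:b} we have $\gamma>n+1-2j>1$, so that $n/(n-j)>2n/(n+\gamma-1)$. The proof of Theorem~\ref{thm:main} is therefore completed by:

\begin{proposition}\label{prop:small}
Let $\gamma=d/2>1$ and $q_0\coloneqq2n/(n+\gamma-1)<q<2$. If the supports of $\chi$ and $a$ are small enough, then $\|U\|_q\lesssim\|F\|_p$ for all $p>1$ close to $1$.
\end{proposition}

The plan is to remove the set on which $F$ concentrates, and to show by \eqref{eq:energy} that little energy remains outside it. For this we need a dispersive estimate with a weight inserted at an intermediate time.

We use the following standard consequence of stationary phase in $d$ of the variables \cite[Ch.~VIII]{Stein}. Let $b$ be supported in a small enough ball around $\eta_0$. Let $\tilde h$ range over a bounded subset of $\hold^\infty$ that is close enough to $h$ in $\hold^2$. Then for each $M$ there is $N$ such that
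\begin{align}\label{eq:stat}
\left|\int\e^{\imag(y\cdot\omega+t\tilde h(\omega))}b(\omega)\dif\omega\right|\lesssim\|b\|_{\hold^N}\langle t\rangle^{-\gamma}\Big(1+\frac{|y|}{\langle t\rangle}\Big)^{-M}.
\end{align}

\begin{lemma}\label{lem:weighted}
Let $R$ be large enough and let $\phi\in\lebe^\infty(\R^{n-1})$ have Fourier support in $\{|\zeta|\leq1/R\}$. For $t_1,t_2>0$, put $T=1+t_1+t_2$ and $r=R+T/R$. Then, for each $M$, the kernel $\Gamma(y',y)$ of $S(t_2)\,\phi\,S(t_1)$ is bounded by a constant multiple of
\[
T^{-\gamma}\Big(1+\frac{|y-y'|}T\Big)^{-M}\min\left\{\|\hat\phi\|_{\mathcal M},\ \Big(1+\frac T{R^2}\Big)^{\frac{n-1}2}\sup_z|\phi(z)|\Big(1+\frac{|z-z_0|}r\Big)^{-M}\right\}.
\]
Here $z_0$ is a point of the segment $[y,y']$, and $\|\cdot\|_{\mathcal M}$ is the total variation norm.
\end{lemma}
\begin{proof}
We have
\[
\Gamma(y',y)=\iint\e^{\imag(y'\cdot\eta'-y\cdot\eta+t_2h(\eta')+t_1h(\eta))}a(\eta')a(\eta)\hat\phi(\eta'-\eta)\dif\eta\dif\eta'.
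\]
Let $t=t_1+t_2$, $\theta=t_2/t$, and $z_0=\theta y+(1-\theta)y'$. We substitute $\eta'=\omega+(1-\theta)\zeta$ and $\eta=\omega-\theta\zeta$. The phase becomes $z_0\cdot\zeta+(y'-y)\cdot\omega+t\tilde h(\omega,\zeta)$, where
\[
\tilde h(\omega,\zeta)=\theta h(\omega+(1-\theta)\zeta)+(1-\theta)h(\omega-\theta\zeta).
\]
Note that $\tilde h(\cdot,0)=h$ and $\partial_\zeta\tilde h(\cdot,0)=0$. Let $\chi_1\in\hold^\infty_c(B_2(0))$ equal $1$ near $\overline{B_1(0)}$. Then $\Gamma(y',y)=\int\e^{\imag z_0\cdot\zeta}J(\zeta)\hat\phi(\zeta)\dif\zeta$, where
\[
J(\zeta)=\chi_1(R\zeta)\int\e^{\imag((y'-y)\cdot\omega+t\tilde h(\omega,\zeta))}a(\eta')a(\eta)\dif\omega.
\]
Put $B=T^{-\gamma}(1+|y-y'|/T)^{-M}$. By \eqref{eq:stat}, $|J|\lesssim B$, which gives the first bound.

For $|\zeta|\leq2/R$, the $\hold^N$--norm in $\omega$ of $t\partial_\zeta^\alpha\tilde h$ is $\lesssim T/R\leq r$ if $|\alpha|=1$, and $\lesssim T\leq r^{|\alpha|}$ if $|\alpha|\geq2$. So \eqref{eq:stat} also gives $|\partial^\alpha J|\lesssim Br^{|\alpha|}$ for all $\alpha$. By the Cauchy--Schwarz inequality and Plancherel's Theorem,
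\[
\int|\hat J(z)|\Big(1+\frac{|z|}r\Big)^M\dif z\lesssim r^{\frac{n-1}2}\sum_{|\alpha|\leq M+n}r^{-|\alpha|}\|\partial^\alpha J\|_2\lesssim B\Big(\frac rR\Big)^{\frac{n-1}2}.
\]
As $\Gamma(y',y)=\int\phi(z)\hat J(z-z_0)\dif z$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $\varepsilon=1/p'$ be small, and normalize so that $\mu=|F|^p\mathscr L^n$ is a probability measure. Fix a large $M$ and write $w_T(x)=(1+|x|/T)^{-M}$ for $x\in\R^n$. H\"older's inequality gives $w_T\star|F|\lesssim T^{n\varepsilon}(w_T\star\mu)^{1-\varepsilon}$. A second application shows that, for any function $0\leq\omega\leq1$,
\begin{align}\label{eq:schur}
\iint w_T(x-x')\omega(x)|F(x)||F(x')|\dif x\dif x'\lesssim T^{2n\varepsilon}\sup_x\omega(x)\big(w_T\star\mu(x)\big)^{1-2\varepsilon}.
\end{align}
The supremum on the right is at most $1$.

\emph{Step 1: the exceptional set.} Let $\Lambda$ be large, and define $R$ by $(\Lambda/R)^n=\Lambda^{\gamma-1}$. Since $1<\gamma\leq(n-1)/2$, we have $\Lambda^{1/2}\leq R\leq\Lambda$. Tile $\R^n$ by cubes of side $R$. Call a cube \emph{good} if it contains a point $x$ such that $\mu(B(x,s))\leq(s/\Lambda)^n$ for all $s>0$, and let $G$ be the union of the good cubes. By the Hardy--Littlewood maximal inequality,
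\begin{align}\label{eq:bad}
\mathscr L^n(\R^n\setminus G)\lesssim\Lambda^n,
\end{align}
so there are $\lesssim\Lambda^{\gamma-1}$ bad cubes. Moreover, for all $x$ and $T$,
\begin{align}\label{eq:good}
w_T\star\mu(x)\lesssim\big((T+R+\dist(x,G))/\Lambda\big)^n.
\end{align}
Take $\vartheta\in\Sch(\R^n)$ with $\vartheta\geq0$, $\vartheta(0)>0$, $\int\vartheta=1$, and Fourier support in the unit ball. Let $\vartheta_R=R^{-n}\vartheta(\cdot/R)$ and $\phi=\vartheta_R\star\mathbf 1_G$. Then $0\leq\phi\leq1$, $\phi\gtrsim1$ on $G$, and $\phi$ decays faster than any power of $\dist(\cdot,G)/R$.

\emph{Step 2: the energy on $G$.} We claim that
\begin{align}\label{eq:claim}
\int\phi|U|^2\dif x\lesssim\Lambda^{1-\gamma+5n\varepsilon}.
\end{align}
We apply \eqref{eq:energy} with the weight $\phi(t,\cdot)$ and integrate in $t$. Writing $x=(s,y)$ and $x'=(s',y')$, we get
\[
\int\phi|U|^2\leq\iint_{s<s'}\mathcal K(x,x')|F(x)||F(x')|,\qquad\mathcal K(x,x')=\int_s^{s'}|\Gamma_t(y',y)|\dif t,
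\]
where $\Gamma_t$ is the kernel of $S(s'-t)\phi(t,\cdot)S(t-s)$. For dyadic $T\geq1$, let $\mathbf I_T$ be the part of this integral where $T\leq1+s'-s<2T$. We distinguish three ranges.

If $T\leq\Lambda$, then $T\leq R^2$. We use the second bound of Lemma~\ref{lem:weighted}, with $2M$ in place of $M$ and with $r\sim R$. The supremum in it is $\lesssim(1+\dist((t,z_0),G)/R)^{-2M}$, and $|(t,z_0)-x|\lesssim T+|y-y'|$. Hence
\[
\mathcal K(x,x')\lesssim T^{1-\gamma}w_T(x-x')\Big(1+\frac{\dist(x,G)}{T+R}\Big)^{-M}.
\]
By \eqref{eq:schur} and \eqref{eq:good},
\[
\mathbf I_T\lesssim T^{1-\gamma+2n\varepsilon}\Big(\frac{T+R}\Lambda\Big)^{n(1-2\varepsilon)}\lesssim\Lambda^{4n\varepsilon}\Big(T^{1-\gamma}\frac{T^n}{\Lambda^n}+\frac{R^n}{\Lambda^n}\Big)\lesssim\Lambda^{1-\gamma+4n\varepsilon}.
\]

If $\Lambda<T\leq\Lambda^2$, the same bound of Lemma~\ref{lem:weighted} gives
\[
\mathcal K(x,x')\lesssim\big(T^{1-\gamma}+T^{1-\gamma+\frac{n-1}2}R^{1-n}\big)w_T(x-x').
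\]
The first term in the bracket is at most $\Lambda^{1-\gamma}$. The second increases with $T$, and at $T=\Lambda^2$ it equals $\Lambda^{2-2\gamma}(\Lambda/R)^{n-1}\leq\Lambda^{1-\gamma}$. So again $\mathbf I_T\lesssim\Lambda^{1-\gamma+4n\varepsilon}$.

If $T>\Lambda^2$, we write $\phi=1-\sum_Q\vartheta_R\star\mathbf 1_Q$, where the sum is over the bad cubes. Each term is a translate of the same Schwartz function at scale $R$. Therefore
\[
\int_s^{s'}\|\widehat{\phi(t,\cdot)}\|_{\mathcal M}\dif t\lesssim T+R\Lambda^{\gamma-1}\leq T+\Lambda^\gamma.
\]
The first bound of Lemma~\ref{lem:weighted} and \eqref{eq:schur} yield $\mathbf I_T\lesssim T^{2n\varepsilon-\gamma}(T+\Lambda^\gamma)$. If $2n\varepsilon<\gamma-1$, the sum of these terms over $T>\Lambda^2$ is $\lesssim\Lambda^{4n\varepsilon}(\Lambda^{2-2\gamma}+\Lambda^{-\gamma})$.

The first two ranges contain $O(\log\Lambda)$ values of $T$, so \eqref{eq:claim} is proved.

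\emph{Step 3: conclusion.} For small $\lambda>0$, choose $\Lambda$ with $\Lambda^{n+\gamma-1}=\lambda^{-2}$. By \eqref{eq:bad} and \eqref{eq:claim},
\[
\mathscr L^n(\{|U|>\lambda\})\lesssim\Lambda^n+\lambda^{-2}\Lambda^{1-\gamma+5n\varepsilon}\lesssim\lambda^{-q_0(1+5\varepsilon)}.
\]
For the remaining $\lambda$, Proposition~\ref{prop:large} with $q=2$ gives the bound $\lambda^{-2}$. Taking $\varepsilon$ so small that $q_0(1+5\varepsilon)<q$, we conclude that $\|U\|_q\lesssim1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cones}}\label{sec:cones}
Light cones have $n-2$ non--zero principal curvatures. The assumptions of Theorem~\ref{thm:main} thus reduce to $j>2$ if $j\geq n/2$, and to $4j>n+4$ if $j<n/2$. Necessity of cancellation was proved without curvature assumptions. So, for part~\ref{it:pos}, it remains to prove $(\mathrm S_2)$ for canceling $\A$ when $n=3,4$.

\subsection{The borderline $j=2$}
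We will reduce to the scalar wave equation, at the price of an even singular integral acting on $\A u$. Such an operator is not bounded on $\lebe^1$. The next lemma shows that, to leading order, it acts on the relevant kernels by multiplication. Let $Q(x)=t^2-|y|^2$.

\begin{lemma}\label{lem:even}
Let $-1<s\leq0$. Let $E$ equal $Q^s$ on one of the cones $\{\pm t>|y|\}$, and $0$ elsewhere. Let $m$ be smooth, even, and $0$--homogeneous on $\R^n\setminus\{0\}$. Then $K\coloneqq(m\varphi)(D)E$ satisfies
\[
K(x)=m(\nabla Q(x))\,\LP_0E(x)+\mathcal R(x),\qquad|\mathcal R(x)|\lesssim\langle x\rangle^{s-1}\qquad(x\neq0).
\]
\end{lemma}
\begin{proof}
Since $E$ is uniformly locally integrable, $K$ and $\LP_0E$ are bounded, together with all their derivatives. So we may assume that $X=|x|$ is large. We have $\mathcal R(x)=\kappa\star E(x)$, where $\hat\kappa=(m-m(\nabla Q(x)))\varphi$. The functions $\kappa$ form a bounded subset of $\Sch$.

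Choose orthonormal coordinates $z$ in which $\nabla Q(x)=2Xe_1$. As $m$ is even and $0$--homogeneous, $\hat\kappa$ vanishes on the line $\R e_1$. Therefore $\kappa$ has integral zero on each hyperplane $\{z_1=\text{const}\}$.

Up to an error that decays rapidly in $X$, we may cut $\kappa$ off smoothly to $|z|\leq cX$, with $c$ small. For these $z$, either $E(x-z)$ vanishes identically, or
\[
E(x-z)=Q(x-z)_+^s=\big(Q(x)-2Xz_1'\big)_+^s,\qquad z_1'\coloneqq z_1-\frac{Q(z)}{2X}.
\]
Here $a_+^s$ means $a^s$ if $a>0$, and $0$ otherwise. We replace $z_1$ by $z_1'$ and keep the other coordinates. This change of variables turns the cut--off density into $\kappa(z')+O(X^{-1}\langle z'\rangle^{-n-1})$. The term $\kappa(z')$ contributes zero. The error contributes $O(X^{s-1})$, since $\int\langle z'\rangle^{-n-1}|b-z_1'|^s\dif z'$ is bounded uniformly in $b\in\R$.
\end{proof}

Let $n\in\{3,4\}$, let $\A$ be canceling, and write $f=\A u$. By Lemma~\ref{lem:null}, there is a null kernel with $\Phi(0)=\id$. Replacing $u$ by $\sum_{|\ell|\leq N}\LP_\ell u$, we may assume that $\hat u$ has compact support in $\R^n\setminus\{0\}$.

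Take a smooth, even, $0$--homogeneous partition of unity $1=\theta_0+\sum_i\theta_i$, where $\theta_0$ vanishes near $\Sigma$ and $\theta_i$ is supported near the $i$--th light cone. The map $v=\theta_0(D)D^{k-2}u$ satisfies \eqref{eq:pieces} with $q=n/(n-2)$ and $p=2$, by Young's inequality and scaling. So Proposition~\ref{prop:besov} bounds it.

Now fix $i$, and let $v$ be a component of $\theta_i(D)D^{k-2}u$. After a linear change of variables, which preserves all the assumptions, the $i$--th cone is $\{Q=0\}$. We patch together the maps of Lemma~\ref{lem:normal}\ref{it:left} on the unit sphere, extend by homogeneity, and symmetrize. This gives a smooth $L$ near the cone with $L\A[\cdot]=Q\id$ and $L(c\xi)=c^{2-k}L(\xi)$ for all real $c\neq0$. Hence
\begin{align}\label{eq:box}
\Box v=m(D)f
\end{align}
for a smooth, even, $0$--homogeneous $m$. We must show that $\|v\|_{n/(n-2)}\lesssim\|f\|_1$.

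\begin{proof}[The case $n=4$]
Let $K$ and $\mathcal R$ be given by Lemma~\ref{lem:even} for the symbol $m^*m$ and for $E=H$, the indicator function of the forward cone. By the identity in \eqref{eq:oneline} and by \eqref{eq:box}, we have for large $N$ that
\[
8\pi\|v\|_2^2=\langle K_N\star f,f\rangle,\qquad K_N(x)=\sum_{|\ell|\leq N}\big(K-K(0)\Phi\big)(2^\ell x).
\]
The terms containing $\Phi$ could be inserted because $\Phi$ is a null kernel. We split
\[
K_N(x)=(m^*m)(\nabla Q(x))\sum_{|\ell|\leq N}\LP_\ell H(x)+\sum_{|\ell|\leq N}\big(\mathcal R-K(0)\Phi\big)(2^\ell x).
\]
The first sum is bounded uniformly in $N$, since $H$ is bounded. Next, $\LP_0H(0)=0$, because $\psi$ is radial with mean zero and $H$ is $0$--homogeneous. Hence $\mathcal R(x)=K(0)+O(|x|)$ near the origin. So $\mathcal R-K(0)\Phi$ is $O(|x|)$ near the origin, and it decays at a power rate at infinity. The second sum is therefore uniformly bounded as well, and $\|v\|_2^2\lesssim\|f\|_1^2$.
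\end{proof}

\begin{proof}[The case $n=3$]
Let $E_\pm$ equal $Q^{-1/2}$ on $\{\pm t>|y|\}$, and $0$ elsewhere. Up to the factor $2\pi$, these are fundamental solutions of $\Box$. So $v=E_\pm\star m(D)f$ for both signs. Let $\mathcal R_\pm$ be the corresponding remainders from Lemma~\ref{lem:even}. Since $E_\pm$ is $(-1)$--homogeneous, summing over frequencies gives
\begin{align}\label{eq:split}
v=\big(m(\nabla Q)E_\pm\big)\star f+Y_\pm\star f,\qquad Y_\pm(x)=\sum_{\ell\in\mathbb Z}2^\ell\mathcal R_\pm(2^\ell x).
\end{align}
The series converges and $|Y_\pm(x)|\lesssim|x|^{-1}$, because $|\mathcal R_\pm(x)|\lesssim\langle x\rangle^{-3/2}$.

We first bound $Y_\pm\star f$. We have $Y_\pm(2x)=Y_\pm(x)/2$ and $|\nabla\mathcal R_\pm(x)|\lesssim1+|x|^{-1}$. Thus, for $|x|\sim|x'|\sim1$,
\[
|Y_\pm(x)-Y_\pm(x')|\lesssim|x-x'|+\sum_{\ell\geq0}\min\{2^{-\ell/2},2^{2\ell}|x-x'|\}\lesssim|x-x'|^{1/5}.
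\]
As $\psi$ has mean zero, it follows that $|\LP_0Y_\pm(x)|\lesssim\langle x\rangle^{-6/5}$. In particular, $\LP_0Y_\pm\in\lebe^{8/3}$. By Young's inequality and scaling, $Y_\pm\star f$ satisfies \eqref{eq:pieces} with $q=3$ and $p'=24$. Proposition~\ref{prop:besov} gives $\|Y_\pm\star f\|_3\lesssim\|f\|_1$.

By \eqref{eq:split}, it remains to bound $\min_\pm E_\pm\star\mu$ in $\lebe^3$, where $\mu=|f|\mathscr L^3$ may be assumed to be a probability measure. By Jensen's inequality,
\begin{align*}
\int\big(\min_\pm E_\pm\star\mu\big)^3&\leq\int(E_+\star\mu)^{3/2}(E_-\star\mu)^{3/2}\\
&\leq\int(E_+^{3/2}\star\mu)(E_-^{3/2}\star\mu)\leq\sup_xE_+^{3/2}\star E_+^{3/2}(x).
\end{align*}
The last convolution vanishes outside the open forward cone. It is Lorentz invariant and $0$--homogeneous, hence constant inside the cone. In the variables $\alpha=t-|y|$ and $\beta=t+|y|$, its value at $(2,0,0)$ is a multiple of
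\[
\iint_{0<\alpha<\beta<2}\big(\alpha\beta(2-\alpha)(2-\beta)\big)^{-3/4}(\beta-\alpha)\dif\alpha\dif\beta<\infty.
\]
This completes the proof of Theorem~\ref{thm:cones}\ref{it:pos}.
\end{proof}

\subsection{Refocusing waves}
The counterexample is an astigmatic beam. It starts focused in half of the transversal directions, and ends focused in the other half. The construction works for any signature.

\begin{proposition}\label{prop:beam}
Let $\A$ be of real principal type, and suppose that $\Sigma$ contains the non--zero null vectors of a non--degenerate indefinite quadratic form. If \eqref{eq:S} holds for some $j<n/2$, then
\begin{align}\label{eq:necessary}
j\geq\frac{n(n+2)}{4(n-1)}\quad\text{for even }n,\qquad j\geq\frac{n(n+1)}{4n-6}\quad\text{for odd }n.
\end{align}
\end{proposition}
\begin{proof}
Write $n-2=2b+e$ with $e\in\{0,1\}$. In suitable linear coordinates, $\xi=(\tau,\eta)$ and $\eta=(\lambda,\eta_1,\eta_2,\eta_3)\in\R\times\R^b\times\R^b\times\R^e$. Near $\xi_0=(0,1,0,0,0)$, the set $\Sigma$ is given by
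\[
\tau=h(\eta)=\frac{q_1(\eta_1)+q_2(\eta_2)+q_3(\eta_3)}\lambda,
\]
where the $q_i$ are non--degenerate quadratic forms. The variable $\eta_3$ is absent if $e=0$. Fix a non--zero bump function $a_0$ supported close to $(1,0,0,0)$. For large $T$, let
\[
\hat g(\eta)=a_0(\lambda,\eta_1,\eta_2,T^{1/2}\eta_3)\,\e^{-\imag Tq_1(\eta_1)/\lambda},\qquad g_t=\e^{\imag th(D_y)}g.
\]
We claim that
\begin{align}\label{eq:ends}
\|g_0\|_1+\|g_T\|_1\lesssim T^{b/2}.
\end{align}
We use the angular decomposition of \cite{SSS}. Split $\hat g_0$ smoothly into $O(T^{b/2})$ pieces, on each of which $|\eta_1/\lambda-c|\lesssim T^{-1/2}$ for some $c$. On such a piece, $q_1(\eta_1)/\lambda$ is a linear function plus $q_1(\eta_1-c\lambda)/\lambda$. In the linear coordinates $(\lambda,T^{1/2}(\eta_1-c\lambda),\eta_2,T^{1/2}\eta_3)$, the piece is therefore a character times a function from a bounded subset of $\hold^\infty_c$. So its inverse Fourier transform has $\lebe^1$--norm $O(1)$. The same argument applies to $\hat g_T$, whose phase is $T(q_2(\eta_2)+q_3(\eta_3))/\lambda$, with $\eta_2$ in place of $\eta_1$. This proves \eqref{eq:ends}.

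For $T/3\leq t\leq2T/3$, stationary phase in $(\eta_1,\eta_2)$ gives $\|g_t\|_\infty\lesssim T^{-b-e/2}$, whereas $\|g_t\|_2^2\sim T^{-e/2}$. Let $q=n/(n-j)<2$. From $\|g_t\|_2^2\leq\|g_t\|_q^q\|g_t\|_\infty^{2-q}$, we obtain
\begin{align}\label{eq:middle}
\|g_t\|_q\gtrsim T^{(2b+e/2)/q-b-e/2}.
\end{align}

Take a real $\zeta\in\Sch(\R)$ with $\int\zeta=1$ and with Fourier support close to $0$. Define $U(t)=(\zeta\star\mathbf 1_{[0,T]})(t)\,g_t$. Then $\hat U$ is supported near $\xi_0$, and $(\tau-h)\hat U=\hat F$ with $F(t)=(\zeta(t)-\zeta(t-T))g_t$. At unit frequencies, the $\lebe^1$--norm of $\e^{\imag sh(D_y)}$ grows at most polynomially in $s$. Hence \eqref{eq:ends} and \eqref{eq:middle} give
\[
\|F\|_1\lesssim T^{b/2},\qquad\|U\|_q\gtrsim T^{(1+2b+e/2)/q-b-e/2}.
\]
Finally, let $u=v(D)U$, with $v$ as in Lemma~\ref{lem:normal}\ref{it:right}. Then $\|\A u\|_1\lesssim\|F\|_1$ and $\|U\|_q\lesssim\|D^{k-j}u\|_q$. Letting $T\to\infty$ in \eqref{eq:S}, we find that
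\[
\Big(n-1-\frac e2\Big)\Big(1-\frac jn\Big)\leq\frac{3(n-2)-e}4,
\]
which is \eqref{eq:necessary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}\ref{it:neg}]
If $j=1$, then \eqref{eq:S} implies ellipticity \cite[Thm.~1.3]{VS}. In the remaining cases $j<n/2$, so Proposition~\ref{prop:beam} applies. Both bounds in \eqref{eq:necessary} exceed $(n+2)/4$, and for $n=5$ the bound is $15/7>2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:second} and examples}\label{sec:second}
\begin{proof}[Proof of Theorem~\ref{thm:second}]
If the quadratic form $\A[\cdot]$ is degenerate, we may assume that $\A$ does not involve $\partial_n$. Testing with $u(x',x_n/\varepsilon)$ as $\varepsilon\downarrow0$ disproves \eqref{eq:second}. If the form is definite, then $I_\A=\R$, and $\mathcal L\neq0$ when $n=2$. So \eqref{eq:second} fails by Theorem~\ref{thm:main}.

Assume now that the form is non--degenerate and indefinite, so that $\A$ is of real principal type and canceling. If $n=2$, then $\A=\partial_1\partial_2$ in suitable coordinates, and \eqref{eq:second} follows by integrating twice. If $n\in\{3,4\}$ and $\pm\A=\Box$, we apply Theorem~\ref{thm:cones}\ref{it:pos}. If $n\geq5$, both bounds in \eqref{eq:necessary} exceed $2$, so \eqref{eq:second} fails.

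The only remaining case is $\A=\Delta_{x'}-\Delta_{x''}$ on $\R^2\times\R^2$. Here we use the pair of circles from \textsc{\'Asgeirsson}'s mean value theorem \cite{Asg}. The Fourier transforms of their normalized arc length measures are $J_0(|\xi'|)$ and $J_0(|\xi''|)$, where $J_0$ is the Bessel function. As $s\mapsto J_0(\sqrt s)$ is entire, the formula
\[
\hat u_\varepsilon(\xi)=\varphi_0(\varepsilon\xi)\,\frac{J_0(|\xi'|)-J_0(|\xi''|)}{|\xi'|^2-|\xi''|^2}
\]
defines a Schwartz function. The function $\A u_\varepsilon$ is a mollification of the difference of the two measures, so $\|\A u_\varepsilon\|_1\lesssim1$. On the other hand,
\[
\liminf_{\varepsilon\downarrow0}\|u_\varepsilon\|_2^2\gtrsim\int_1^\infty\int_{r+1}^{r+2}\frac{(J_0(r)-J_0(s))^2}{(r^2-s^2)^2}\,rs\dif s\dif r=\infty,
\]
because $J_0(r)=(2/\pi r)^{1/2}\cos(r-\pi/4)+O(r^{-3/2})$.
\end{proof}

\begin{example}[Elastic waves]
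Let $\A u=\partial_t^2u-\mu\Delta_yu-(\lambda+\mu)\nabla_y\operatorname{div}_yu$, acting on $\R^{n-1}$--valued maps, with $n\geq3$, $\mu>0$, and $\lambda+\mu>0$. Then $\A$ is of real principal type and $\Sigma$ consists of two light cones. On the cone $\tau^2=\mu|\eta|^2$ we have $\im\A[\xi]=\R\eta$, so $\A$ is canceling. By Theorem~\ref{thm:cones},
\[
\|u\|_{\lebe^3(\R^{1+2})}\lesssim\|\A u\|_{\lebe^1},\qquad\|u\|_{\lebe^2(\R^{1+3})}\lesssim\|\A u\|_{\lebe^1},
\]
and the corresponding inequality fails in four or more space dimensions.
\end{example}

\begin{example}\label{ex:knapp}
Let $n\geq3$ and $\A=\partial_1^k-\partial_2^k-\ldots-\partial_n^k$, with $k$ even. The sections of $\Sigma$ are convex of type at most $k$, so $\Sigma$ has Fourier decay $\gamma=(n-2)/k$ by \cite{BNW}. For $n/2\leq j\leq\min\{k,n-1\}$, Theorem~\ref{thm:main} gives \eqref{eq:S} if $\gamma>(n-j)/j$.

Conversely, let $\hat u$ be a bump function adapted to the box $\xi_2\sim1$, $|\xi_1-\xi_2|\leq T^{-1}$, $|\xi_i|\leq T^{-1/k}$ for $i\geq3$. Then $\|\A u\|_1\lesssim T^{-1}\|u\|_1$ and $\|D^{k-j}u\|_{n/(n-j)}\sim T^{-(1+\gamma)j/n}\|u\|_1$. So \eqref{eq:S} fails if $\gamma<(n-j)/j$.
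\end{example}

\begin{remark}\label{rk:hyperplane}
Let $\A$ be of real principal type. Being smooth and semialgebraic, $\Sigma$ is real analytic \cite[Prop.~8.1.8]{BCR}. If the algebraic cone $\Sigma\cup\{0\}$ contains no hyperplane, then no open piece of $\Sigma$ lies in a hyperplane. So $\Sigma$ is of finite type, and it has some Fourier decay $\gamma>0$ \cite[Ch.~VIII, Sec.~3.2]{Stein}. For all such operators, \eqref{eq:WC} characterizes the $\lebe^\infty$--estimate.

Hyperplanes do have to be excluded. The operator $\partial_1\Delta$ on $\R^3$ is of real principal type and canceling. Testing $(\mathrm S_3)$ with $g(x_1/T)v(x_2,x_3)$ and letting $T\to\infty$ would give the false inequality $\|v\|_\infty\lesssim\|\Delta v\|_1$ in the plane.
\end{remark}

\begin{remark}
Theorem~\ref{thm:general} also applies to characteristic sets of higher codimension, smooth or not. Let $n/2\leq j\leq\min\{k,n-1\}$. Suppose that $\bigcap_{\xi\notin\Sigma\cup\{0\}}\im\A[\xi]=\{0\}$ and that $\A^\dagger[\cdot]\in\lebe^s(\mathbb S^{n-1})$ for some $s>n/j$. The construction of Lemma~\ref{lem:null}, with all points $\xi_i$ outside $\Sigma$, gives a null kernel with $\Phi(0)=\id$. The Hausdorff--Young and H\"older inequalities give
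\[
\|\LP_0u\|_{n/(n-j)}\lesssim\|\varphi\hat u\|_{n/j}\lesssim\|\widehat{\A u}\|_{p'}\lesssim\|\A u\|_p
\]
for $p$ close to $1$. Hence \eqref{eq:S} holds.
\end{remark}

\begin{remark}
Let $\bv^\A(\R^n)$ be the space of $u\in\lebe^1(\R^n,V)$ such that $\A u$ is a bounded measure. By mollification and truncation, \eqref{eq:S} implies that $D^{k-j}u\in\lebe^{n/(n-j)}$ for all $u\in\bv^\A(\R^n)$. For non--elliptic $\A$ this has no local counterpart, because of the plane waves used in \cite{R} to show that ellipticity is necessary for $\lebe^p$--differentiability. Thus ellipticity is required for the pointwise theory of $\bv^\A_{\mathrm{loc}}$, whereas for the global inequalities it can be replaced by curvature.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Agmon} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.
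\bibitem{Asg} L.~\'Asgeirsson, \emph{\"Uber eine Mittelwertseigenschaft von L\"osungen homogener linearer partieller Differentialgleichungen 2.~Ordnung mit konstanten Koeffizienten}, Math. Ann. 113 (1937), 321--346.
\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{BB} J.~Bourgain, H.~Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. 9 (2007), 277--315.
\bibitem{BVS} P.~Bousquet, J.~Van Schaftingen, \emph{Hardy--Sobolev inequalities for vector fields and canceling linear differential operators}, Indiana Univ. Math. J. 63 (2014), 1419--1445.
\bibitem{BNW} J.~Bruna, A.~Nagel, S.~Wainger, \emph{Convex hypersurfaces and Fourier transforms}, Ann. of Math. 127 (1988), 333--365.
\bibitem{Dencker} N.~Dencker, \emph{On the propagation of polarization sets for systems of real principal type}, J. Funct. Anal. 46 (1982), 351--372.
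\bibitem{Gagliardo} E.~Gagliardo, \emph{Propriet\`a di alcune classi di funzioni in pi\`u variabili}, Ricerche Mat. 7 (1958), 102--137.
\bibitem{Goldberg} M.~Goldberg, \emph{The Helmholtz equation with $L^p$ data and Bochner--Riesz multipliers}, Math. Res. Lett. 23 (2016), 1665--1679.
\bibitem{GS} M.~Goldberg, D.~Stolyarov, \emph{Restrictions of higher derivatives of the Fourier transform}, Trans. Amer. Math. Soc. Ser. B 7 (2020), 46--96.
\bibitem{JKL} E.~Jeong, Y.~Kwon, S.~Lee, \emph{Uniform Sobolev inequalities for second order non-elliptic differential operators}, Adv. Math. 302 (2016), 323--350.
\bibitem{KRS} C.~Kenig, A.~Ruiz, C.~Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987), 329--347.
\bibitem{KMS} S.~Kislyakov, D.~Maksimov, D.~Stolyarov, \emph{Differential expressions with mixed homogeneity and spaces of smooth functions they generate in arbitrary dimension}, J. Funct. Anal. 269 (2015), 3220--3263.
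\bibitem{Littman} W.~Littman, \emph{Fourier transforms of surface-carried measures and differentiability of surface averages}, Bull. Amer. Math. Soc. 69 (1963), 766--770.
\bibitem{MOV} J.~Mateu, J.~Orobitg, J.~Verdera, \emph{Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings}, J. Math. Pures Appl. 91 (2009), 402--431.
\bibitem{Mazya} V.~Maz'ya, \emph{Estimates for differential operators of vector analysis involving $L^1$-norm}, J. Eur. Math. Soc. 12 (2010), 221--240.
\bibitem{PVS} A.~Ponce, J.~Van Schaftingen, \emph{The continuity of functions with $N$-th derivative measure}, Houston J. Math. 33 (2007), 927--939.
\bibitem{R} B.~Rai\c{t}\u{a}, \emph{Critical $\lebe^p$-differentiability of $\bv^\A$-maps and canceling operators}, Trans. Amer. Math. Soc. 372 (2019), 7297--7326.
\bibitem{Riesz} M.~Riesz, \emph{L'int\'egrale de Riemann--Liouville et le probl\`eme de Cauchy}, Acta Math. 81 (1949), 1--223.
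\bibitem{SSS} A.~Seeger, C.~Sogge, E.~M.~Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991), 231--251.
\bibitem{Stein} E.~M.~Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.
\bibitem{StoBil} D.~Stolyarov, \emph{Bilinear embedding theorems for differential operators in $\R^2$}, J. Math. Sci. 209 (2015), 792--807.
\bibitem{StoSurf} D.~Stolyarov, \emph{Functions whose Fourier transform vanishes on a surface}, in: 50 years with Hardy spaces, Birkh\"auser, 2018.
\bibitem{StoHLS} D.~Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. 213 (2022), 844--889.
\bibitem{VS} J.~Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. 15 (2013), 877--921.
\end{thebibliography}
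\end{document}
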